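\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}[section]
\newtheorem{nota}{Notation}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\title{Absence of type I blow-up for Schr\"odinger maps on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finite time blow-up for Schr\"odinger maps from $\R^2$ to $\Sp^2$, with arbitrary energy and without symmetry. We prove that a singularity never forms at the self-similar rate: if $T$ is the blow-up time, then $\sqrt{T-t}\,\|\na u(t)\|_{L^\infty}$ is unbounded, even after division by a small power of $|\log(T-t)|$. The analogous statement holds for a H\"older norm of exponent less than $1$. Two estimates are combined: (1) at the parabolic scale, the solution is close in $L^2$ to its trace at time $T$, with an error which is square summable over scales, (2) a Lipschitz bound allows only polynomial, rather than exponential, growth of the $\dot H^3$ norm. The second estimate comes from a null structure in the derivative of a higher order energy, which we exploit with an interaction Morawetz inequality and the bilinear restriction theorem.
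\end{abstract}

\section{Introduction}

Consider the Schr\"odinger map equation for $u:[0,T)\times\R^2\to\Sp\subset\R^3$:
\begin{equation}\label{eq:sm}
\pa_t u=u\times\Delta u,\qquad u|_{t=0}=u_0 .
\end{equation}
This is the Landau--Lifshitz equation for an isotropic planar ferromagnet without damping, and $u$ is the direction of the magnetization. Its \emph{energy}
\begin{equation}
E:=\frac12\int_{\R^2}|\na u(t,x)|^2\,\dd x
\end{equation}
is conserved. Both the equation and the energy are invariant under the scaling $u\mapsto u(\ell^2t,\ell x)$, so that the problem is energy critical. We work in the usual class of strong solutions.

\begin{defi}
A map $u_0:\R^2\to\Sp$ is \emph{admissible} if $\na u_0\in H^2(\R^2)$. By a \emph{solution} on $[0,T)$ we mean a solution of \eqref{eq:sm} such that $\na u\in L^\infty(0,T';H^2(\R^2))$ for all $T'<T$. It is \emph{smooth} if this holds with $H^k$ in place of $H^2$, for every $k$.
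\end{defi}

The local theory goes back to \cite{SSB,DW,McG}. We use it in the form given by de Laire and Gravejat \cite{dLG} (see also \cite[Section 2.1]{dL}).

\begin{thm}[\cite{dLG}]\label{thm:local}
Let $u_0$ be admissible. Then \eqref{eq:sm} has a unique maximal solution $u$, defined on an interval $[0,T)$. Its energy is constant, $\na u\in C([0,T);H^1)$, and $u$ is smooth if $\na u_0\in H^k$ for all $k$. If $T<+\infty$, then
\begin{equation}\label{eq:crit}
\int_0^T\|\na u(t)\|_{L^\infty}^2\,\dd t=+\infty .
\end{equation}
If $T'<T$ and $u_0^n$ are admissible with $u_0^n-u_0\to0$ in $H^3$, then the corresponding solutions exist on $[0,T']$ for $n$ large, and $\na u^n\to\na u$ in $C([0,T'];H^1)$.
\end{thm}

When the maximal time $T$ is finite, we say that $u$ \emph{blows up at $T$}. As for other geometric flows, the blow-up is said to be of \emph{type I} if it takes place at the rate given by scaling, that is
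\begin{equation}\label{eq:typeI}
\sup_{t<T}\sqrt{T-t}\,\|\na u(t)\|_{L^\infty}<+\infty,
\end{equation}
and of \emph{type II} otherwise. Our purpose is to decide whether type I blow-up can occur.

\subsection{Known results on the rate of blow-up}

Solutions with small energy are global, by the theorem of Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}. So are equivariant solutions with energy less than $4\pi$ \cite{BIKT2}, and equivariant solutions close to a harmonic map of degree at least $3$ \cite{GNT}. Singularities do form near the harmonic map of degree one. In the equivariant class, Merle, Rapha\"el and Rodnianski \cite{MRR} constructed solutions which concentrate this map at a scale comparable to $(T-t)/|\log(T-t)|^2$, and Perelman \cite{Per} obtained the scales $(T-t)^{1/2+\nu}$ for $\nu>1$. Further rates are constructed in \cite{JXYZ}. These are examples of type II blow-up.

Much less is known about an arbitrary singularity. Besides \eqref{eq:crit}, there is the continuation criterion of Dodson and Smith \cite{DS}, which involves a space-time norm of $L^4$ type and applies below the energy $4\pi$ (see also \cite{CH}). Energy estimates give
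\begin{equation}\label{eq:scalingbounds}
\liminf_{t\to T}\,(T-t)\|\na^3u(t)\|_{L^2}>0,\qquad \limsup_{t\to T}\sqrt{T-t}\,\|\na u(t)\|_{L^\infty}>0 .
\end{equation}
To our knowledge, it was not known for general data whether these rates can be attained.

For related critical equations, the exclusion of the self-similar regime is one of the first steps in the study of singularities. We refer to Struwe \cite{Str} and Topping \cite{Top} for the harmonic map heat flow of surfaces, and to Sterbenz and Tataru \cite{ST} for wave maps. These works rely on the dissipation of energy or on the finite speed of propagation, and \eqref{eq:sm} has neither. For the mass critical nonlinear Schr\"odinger equation, the self-similar rate was excluded by Merle and Rapha\"el \cite{MR} near the ground state, and recently by Kwak and Kwon \cite{KK} for arbitrary mass. That equation has a conservation law one derivative above the critical regularity. No such law is known for \eqref{eq:sm}.

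\subsection{Main results}

We denote by $[u]_\alpha:=\sup_{x\neq y}|u(x)-u(y)|/|x-y|^\alpha$ the H\"older seminorm of exponent $\alpha$.

\begin{thm}\label{thm:main}
Let $\alpha=999/1000$ and $\theta=1/4000$. If a solution $u$ of \eqref{eq:sm} blows up at $T<+\infty$, then
\begin{equation}
\limsup_{t\to T}\ \frac{(T-t)^{\alpha/2}\,[u(t)]_\alpha}{|\log(T-t)|^{\theta}}=+\infty .
\end{equation}
\end{thm}

Since $[u]_\alpha\le 2\|\na u\|_{L^\infty}^\alpha$ and $[u]_\alpha\le C\|\na u\|_{L^2}^{1-\alpha}\|\na^2u\|_{L^2}^\alpha$, this answers the question above.

\begin{coro}\label{coro:main}
Every finite time blow-up for \eqref{eq:sm} is of type II. More precisely,
\begin{equation}
\limsup_{t\to T}\frac{\sqrt{T-t}\,\|\na u(t)\|_{L^\infty}}{|\log(T-t)|^{\theta}}
=\limsup_{t\to T}\frac{\sqrt{T-t}\,\|\na^2 u(t)\|_{L^2}}{|\log(T-t)|^{\theta}}=+\infty .
\end{equation}
\end{coro}

\begin{rem}
Theorem~\ref{thm:main} contains a continuation criterion below the Lipschitz regularity of \eqref{eq:crit}, valid at any energy: a solution persists as long as $[u(t)]_\alpha$ stays bounded.
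\end{rem}

\begin{rem}
We have not tried to optimize $\alpha$ and $\theta$, and do not expect them to be sharp. We do not know whether the upper limits can be replaced by limits.
\end{rem}

Theorem~\ref{thm:main} will be deduced from two results. The first one improves the first bound in \eqref{eq:scalingbounds}.

\begin{thm}\label{thm:H3}
If a solution $u$ blows up at $T<+\infty$, then
\begin{equation}\label{eq:H3}
\lim_{t\to T}\,(T-t)\|\na^3u(t)\|_{L^2}=+\infty,\qquad
\int_0^T\Big((T-t)\|\na^3u(t)\|_{L^2}\Big)^{-4}\frac{\dd t}{T-t}\le C(E).
\end{equation}
\end{thm}

The second one bounds the $\dot H^3$ norm in terms of the Lipschitz norm, in a scale invariant way and with no exponential loss.

\begin{thm}\label{thm:growth}
Let $\delta=1/100$. Let $u$ be a solution on $[0,T)$ and let $t<T$. Assume that $\|\na u(s)\|_{L^\infty}\le\ell(s)$ on $[0,t]$, where $\ell$ is positive, continuous and nondecreasing. Then
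\begin{equation}\label{eq:growth}
\|\na^3u(t)\|_{L^2}\le C(E)\left(\|\na^3u_0\|_{L^2}+\ell(t)^2+\Big(\int_0^t\ell(s)^{2+\delta}\,\dd s\Big)^{2/\delta}\right).
\end{equation}
\end{thm}

Let us describe the proofs. The equation can be written as the conservation law $\pa_tu=\pa_k(u\times\pa_ku)$, whose flux is controlled by the energy. An oscillation of $u(t)$ at the scale $\sqrt{T-t}$ therefore leaves a trace on $u(T)$. As $u(T)$ has finite energy, these oscillations are square summable over dyadic times. This is related to the use of the local conservation of mass by Kenig and Merle \cite{KM} for the energy critical nonlinear Schr\"odinger equation, and it leads to Theorem~\ref{thm:H3}.

This argument does not exclude \eqref{eq:typeI}, because the equation has no smoothing effect. If $\|\na u(t)\|_{L^\infty}\le A/\sqrt{T-t}$, the Gronwall lemma only bounds $\|\na^3u(t)\|_{L^2}$ by $(T-t)^{-CA^2}$. This leaves room for a singularity made of waves of small amplitude, whose frequency $N$ is much larger than $(T-t)^{-1/2}$. Theorem~\ref{thm:growth} rules out such a cascade, and it is the main part of the paper.

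The idea is that the frequency can only grow quickly when waves with different velocities overlap. We show that the derivative of a higher order energy is the pairing of the divergence of the stress tensor with a momentum density, and this pairing is small on a wave with a single local frequency. We then distinguish two kinds of regions. Where $\pa_tu$ has a large local $L^2$ norm, an interaction Morawetz inequality shows that it essentially has a single local frequency. Where this norm is small, we use dispersion. The Strichartz inequality just fails to cover the latter regions, and the missing power of $N$ is provided by the bilinear restriction theorem of Tao \cite{Tao}.

\bigskip

Section~\ref{sec2} deals with the parabolic scale. Section~\ref{sec3} collects covariant identities and higher order energy estimates. The key estimate on the higher energy is proved in Section~\ref{sec4}, and the three theorems are deduced in Section~\ref{sec5}.

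\begin{nota}
We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $E$, and $a\approx b$ if $a\lesssim b\lesssim a$. The norm of $L^q(\R^2)$ is $\|\cdot\|_q$. Repeated indices $j,k$ are summed over $\{1,2\}$. For $\mu\in2^\Z$, $P_\mu$ is a Littlewood--Paley projection with symbol supported in $\{\mu/2\le|\xi|\le2\mu\}$. We fix a nonnegative $\eta\in C_c^\infty(B(0,1))$ with integral $1$, and set $\eta_\lambda(x)=\lambda^2\eta(\lambda x)$. Finally,
$$
X(t):=\|\na^3u(t)\|_2=\|\na\Delta u(t)\|_2 .
$$
\end{nota}

\section{Behavior at the parabolic scale}\label{sec2}

The following estimate holds for every solution, with constants which depend only on the energy.

\begin{propo}\label{propo:trace}
Let $u$ be a solution on $[0,T)$, with $T<+\infty$. There is a map $u^*:\R^2\to\Sp$, with $\|\na u^*\|_2^2\le2E$, and a function $\omega\ge0$ on $(0,+\infty)$ satisfying
\begin{equation}\label{eq:omega}
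\omega\lesssim1,\qquad\lim_{s\to0}\omega(s)=0,\qquad\int_0^{+\infty}\omega(s)^2\,\frac{\dd s}{s}\lesssim1,
\end{equation}
such that the following holds. For $t\in[0,T)$, $s=T-t$ and $U_s:=e^{s\Delta}u^*$,
\begin{equation}\label{eq:trace}
\frac{\|u(t)-u^*\|_2+\|u(t)-U_s\|_2}{\sqrt s}+\sqrt s\,\|\na U_s\|_\infty+s\|\na^3U_s\|_2\lesssim\omega(s).
\end{equation}
\end{propo}

\begin{proof}
Since $\pa_tu=\pa_k(u\times\pa_ku)$ belongs to $C([0,T);L^2)$, we have for $t'<t<T$
$$
\frac12\frac{\dd}{\dd t}\|u(t)-u(t')\|_2^2=\int_{\R^2}\pa_ku(t')\cdot(u\times\pa_ku)(t)\,\dd x\le2E .
$$
Hence $u(t)-u_0$ has a limit $u^*-u_0$ in $L^2$ as $t\to T$. Clearly $|u^*|=1$ and $\|\na u^*\|_2^2\le2E$. Set
$$
\omega(s):=\sum_{\mu\in2^\Z}\min\Big(\mu\sqrt s,\frac1{\mu\sqrt s}\Big)\|P_\mu\na u^*\|_2 .
$$
By Cauchy--Schwarz, $\omega(s)^2\lesssim\sum_\mu\min(\mu\sqrt s,(\mu\sqrt s)^{-1})\|P_\mu\na u^*\|_2^2$, which implies \eqref{eq:omega}. The function $u^*-U_s$ is obtained from $\na u^*$ by a Fourier multiplier bounded by $\min(s|\xi|,|\xi|^{-1})$. The Plancherel and Bernstein inequalities thus give
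\begin{equation}\label{eq:heat}
\frac{\|u^*-U_s\|_2}{\sqrt s}+\sqrt s\,\|\na U_s\|_\infty+\sqrt s\,\|\Delta U_s\|_2+s\|\na^3U_s\|_2\lesssim\omega(s).
\end{equation}

We now fix $s$ and let $w(t'):=u(t')-U_s\in H^2$, for $t'\in[T-s,T)$. An integration by parts yields
$$
\frac12\frac{\dd}{\dd t'}\|w\|_2^2
=\int_{\R^2} w\cdot\big(u\times\Delta w+u\times\Delta U_s\big)\,\dd x
=\int_{\R^2} w\cdot\big(-\pa_ku\times\pa_kw+u\times\Delta U_s\big)\,\dd x .
$$
As $-\pa_ku\times\pa_kw=\pa_ku\times\pa_kU_s$, the right-hand side is bounded in absolute value by
$$
\|w\|_2\big(\sqrt{2E}\,\|\na U_s\|_\infty+\|\Delta U_s\|_2\big)\lesssim\|w\|_2\,\frac{\omega(s)}{\sqrt s}.
$$
Integrating backward from $T$, we get $\|u(T-s)-U_s\|_2\le\|u^*-U_s\|_2+C\sqrt s\,\omega(s)$. Together with \eqref{eq:heat}, this proves \eqref{eq:trace}.
\end{proof}

This already restricts the scale of any bubble. For the harmonic map heat flow, a comparable bound is due to Topping \cite{Top}.

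\begin{coro}
Let $u$ be as in Proposition~\ref{propo:trace}. Let $B_t$ be balls whose radius $r(t)$ is measurable and tends to $0$ as $t\to T$, and assume that
$$
\liminf_{t\to T}\ \inf_{c\in\R^3}\frac{\|u(t)-c\|_{L^2(B_t)}}{r(t)}>0 .
$$
Then $r(t)=o(\sqrt{T-t})$, and $r(t)^2/(T-t)^2$ is integrable near $T$.
\end{coro}

\begin{proof}
By the Poincar\'e inequality, $\inf_c\|u^*-c\|_{L^2(B_t)}\lesssim r(t)\|\na u^*\|_{L^2(B_t)}=o(r(t))$. Therefore $r(t)=O(\|u(t)-u^*\|_2)$ as $t\to T$, and we conclude with \eqref{eq:omega} and \eqref{eq:trace}.
\end{proof}

\section{Preliminaries for the higher order estimates}\label{sec3}

In Sections~\ref{sec31} and~\ref{sec32}, $u$ is a smooth solution. This justifies all integrations by parts.

\subsection{Covariant derivatives and the equation for the time derivative}\label{sec31}

Set $\psi_k:=\pa_ku$ and $\vp:=\pa_tu$. For a field $V$ such that $V\cdot u=0$, and for $a\in\{t,1,2\}$, define
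$$
JV:=u\times V,\qquad D_aV:=\pa_aV+(\pa_au\cdot V)\,u .
$$
The derivatives $D_a$ are compatible with the scalar product and commute with $J$, which is the rotation by $\pi/2$ in the tangent plane. Moreover,
\begin{equation}\label{eq:comm}
D_a\pa_bu=D_b\pa_au,\qquad [D_a,D_b]V=(\pa_bu\cdot V)\pa_au-(\pa_au\cdot V)\pa_bu=-(J\pa_au\cdot\pa_bu)\,JV .
\end{equation}
We write $DV=(D_1V,D_2V)$ and $D^2=D_kD_k$. Equation \eqref{eq:sm} reads $\vp=JD_k\psi_k$, or equivalently $\Delta u=-J\vp-|\na u|^2u$. Applying $D_t$ and using \eqref{eq:comm}, we find
\begin{equation}\label{eq:phi}
D_t\vp=JD^2\vp+W,\qquad W:=F_k\psi_k,\qquad F_k:=J\vp\cdot\psi_k .
\end{equation}
Note that $[D_t,D_k]=-F_kJ$. It will be essential that $F$ is a divergence:
\begin{equation}\label{eq:stress}
F_k=-\Delta u\cdot\pa_ku=-\pa_jS_{jk},\qquad S_{jk}:=\psi_j\cdot\psi_k-\tfrac12\delta_{jk}|\na u|^2 .
\end{equation}
Since $|\na u|^2=-u\cdot\Delta u$, these formulas imply the pointwise bounds
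\begin{equation}\label{eq:point}
\begin{gathered}
|\vp|+|\na u|^2\lesssim|\na^2u|,\qquad |F|\le|\na u||\vp|,\qquad |\na F|\lesssim|\na u||D\vp|+|\na^2u|^2,\\
|DW|\lesssim|\na u|^2|D\vp|+|\na u||\na^2u|^2,\qquad \big||\na\Delta u|-|D\vp|\big|\lesssim|\na u||\na^2u| .
\end{gathered}
\end{equation}
We shall also use the following consequences of the Gagliardo--Nirenberg inequalities:
\begin{equation}\label{eq:GN}
\|\na^2u\|_2^2+\|\na u\|_4^4+\|\na u\|_\infty^2\lesssim X,\qquad\|\na^2u\|_4^2\lesssim\|\na u\|_\infty X\lesssim X^{3/2}.
\end{equation}

The \emph{mass} and \emph{momentum} densities of $\vp$ are
$$
\rho:=|\vp|^2,\qquad p_k:=J\vp\cdot D_k\vp .
$$

\begin{lem}\label{lem:laws}
We have
\begin{equation}
\pa_t\rho=-2\pa_kp_k+2\vp\cdot W,\qquad
\pa_tp_j=-2\pa_k(D_j\vp\cdot D_k\vp)+\tfrac12\pa_j\Delta\rho+R_j,
\end{equation}
where $R_j=JW\cdot D_j\vp+J\vp\cdot D_jW-F_j\rho-2(J\psi_k\cdot\psi_j)p_k$.
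\end{lem}

\begin{proof}
The first identity follows from \eqref{eq:phi} and $\pa_kp_k=J\vp\cdot D^2\vp$. For the second one, \eqref{eq:comm} and \eqref{eq:phi} give
$$
\pa_tp_j=\pa_j(\vp\cdot D^2\vp)-2D_j\vp\cdot D^2\vp+JW\cdot D_j\vp+J\vp\cdot D_jW-F_j\rho .
$$
It remains to insert $\vp\cdot D^2\vp=\frac12\Delta\rho-|D\vp|^2$ and
\[
D_j\vp\cdot D^2\vp=\pa_k(D_j\vp\cdot D_k\vp)-\tfrac12\pa_j|D\vp|^2+(J\psi_k\cdot\psi_j)p_k .\qedhere
\]
\end{proof}

\subsection{Two higher order energies}\label{sec32}

\begin{defi}
For $\ell>0$, we set
$$
G:=\|D\vp\|_2^2+\|\na u\|_4^8,\qquad H_\ell:=\|D\vp\|_2^2-\|F\|_2^2+(E+1)\ell^4 .
$$
\end{defi}

Up to the constant, $H_\ell$ is the second variation of the energy in the direction $\pa_tu$. Energies built on time derivatives appear in \cite{SSB,dLG} for \eqref{eq:sm}. Planchon, Tzvetkov and Visciglia \cite{PTV} used modified energies of this kind to obtain polynomial bounds on Sobolev norms for the nonlinear Schr\"odinger equation.

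\begin{lem}\label{lem:energies}
We have
\begin{equation}\label{eq:G}
G\approx X^2,\qquad \Big|\frac{\dd G}{\dd t}\Big|\lesssim\|\na u\|_\infty^2\,G,
\end{equation}
and
\begin{equation}\label{eq:H}
\frac{\dd H_\ell}{\dd t}=-4\int_{\R^2}F_kp_k\,\dd x .
\end{equation}
At any time when $\|\na u\|_\infty\le\ell$, there holds
\begin{equation}\label{eq:coercive}
H_\ell\approx X^2+\ell^4 .
\end{equation}
\end{lem}

\begin{proof}
From $D_tD_k\vp=D_kD_t\vp-F_kJ\vp$ and \eqref{eq:phi}, we get
\begin{equation}\label{eq:dDphi}
\frac12\frac{\dd}{\dd t}\|D\vp\|_2^2=-\int_{\R^2} W\cdot D^2\vp\,\dd x-\int_{\R^2} F_kp_k\,\dd x .
\end{equation}
On the other hand, $\pa_tF_k=(-D^2\vp+JW)\cdot\psi_k+p_k$. As $JW\cdot W=0$,
$$
\frac12\frac{\dd}{\dd t}\|F\|_2^2=-\int_{\R^2} W\cdot D^2\vp\,\dd x+\int_{\R^2} F_kp_k\,\dd x .
$$
Subtracting gives \eqref{eq:H}.

By \eqref{eq:point} and \eqref{eq:GN}, $\big|X-\|D\vp\|_2\big|\lesssim\|\na u\|_4X^{3/4}\lesssim X$. This shows that $G\lesssim X^2$ and, by Young's inequality, that $X^2\lesssim G$. After an integration by parts, the right-hand side of \eqref{eq:dDphi} is bounded by
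$$
\big(\|DW\|_2+\|\na u\|_\infty\|\vp\|_4^2\big)\|D\vp\|_2\lesssim\|\na u\|_\infty^2X^2 .
$$
Furthermore $\frac{\dd}{\dd t}\|\na u\|_4^4=4\int|\na u|^2\psi_k\cdot D_k\vp\,\dd x=O(\|\na u\|_\infty^2X)$. This proves \eqref{eq:G}.

Finally, $\|\vp\|_2^2=\int JD_k\vp\cdot\psi_k\,\dd x\le\sqrt{2E}\,\|D\vp\|_2$. If $\|\na u\|_\infty\le\ell$, we deduce
$$
\|F\|_2^2\le\ell^2\|\vp\|_2^2\le\tfrac12\|D\vp\|_2^2+E\ell^4,\qquad\|\na u\|_4^8\le4E^2\ell^4 .
$$
Thus $H_\ell\approx\|D\vp\|_2^2+\ell^4\approx G+\ell^4$, which is \eqref{eq:coercive}.
\end{proof}

\subsection{Approximation by smooth solutions}

\begin{lem}\label{lem:approx}
Let $u$ be a solution on $[0,T)$ and let $T'<T$. There are smooth solutions $u^n$ on $[0,T']$ such that $u^n(0)-u_0\to0$ in $H^3$, $\na u^n\to\na u$ uniformly on $[0,T']\times\R^2$, and $u^n(t)-u(t)\rightharpoonup0$ in $H^3$ for all $t\le T'$. Moreover, $G$ is locally Lipschitz on $[0,T)$ and \eqref{eq:G} holds for $u$, the second estimate being valid almost everywhere.
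\end{lem}

\begin{proof}
Take $u^n(0)=\eta_n*u_0/|\eta_n*u_0|$, for $n$ large. By Theorem~\ref{thm:local} and the inequality $\frac{\dd}{\dd t}\|u^n-u\|_2\le\|\Delta(u^n-u)\|_2$, we have $u^n-u\to0$ in $C([0,T'];H^2)$. With $X_n=\|\na^3u^n\|_2$, interpolation and \eqref{eq:G} give
$$
\|\na u^n-\na u\|_\infty^2\lesssim\|\na u^n-\na u\|_2\,(X_n+X),\qquad
X_n(t)\lesssim X_n(0)\exp\Big(C\int_0^t\|\na u^n\|_\infty^2\,\dd s\Big).
$$
By a continuity argument, $X_n$ is bounded on $[0,T']$ uniformly for $n$ large, and the stated convergences follow.

The proof of $G\approx X^2$ applies to any admissible map. Since $G$ is lower semicontinuous under the above convergences, and converges at $t=0$, we obtain $G(t)\le G(0)\exp(C\int_0^t\|\na u\|_\infty^2\,\dd s)$. We may start from any time instead of $0$, and use the symmetry $u\mapsto-u(-t)$. Hence $G(t)\le G(t')\exp\big(C\big|\int_{t'}^t\|\na u\|_\infty^2\,\dd s\big|\big)$ for all $t,t'<T$, which gives the last assertion.
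\end{proof}

\section{Sublinear growth of the higher energy}\label{sec4}

This section is devoted to the following estimate. Recall that $\delta=1/100$.

\begin{propo}\label{propo:key}
There is an absolute constant $\eps_0\in(0,1]$ with the following property. Let $u$ be a smooth solution on an interval $I=[t_0,t_1]$ of length at most $1$, with $|\na u|\le\eps_0$ on $I\times\R^2$. Define $N\ge1$ by $N^2:=1+\sup_IX$. Then
\begin{equation}\label{eq:key}
\Big|\int_I\int_{\R^2}F_kp_k\,\dd x\,\dd t\Big|\lesssim N^{4-\delta}.
\end{equation}
\end{propo}

We keep these assumptions throughout the section. The constant $\eps_0$ is fixed in Lemma~\ref{lem:frame}. By \eqref{eq:point}, \eqref{eq:GN} and \eqref{eq:G}, we have on $I$
\begin{equation}\label{eq:sizes}
\|\na^2u\|_2+\|\na^2u\|_4\lesssim N,\qquad\|D\vp\|_2+\|\na F\|_2+\|DW\|_2\lesssim N^2,\qquad\|S\|_1+\|S\|_\infty\lesssim1,
\end{equation}
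and $|W|\le|F|\le|\vp|\lesssim|\na^2u|$. The H\"older inequality alone thus bounds the left-hand side of \eqref{eq:key} by $CN^4$.

Choose a nonnegative $\chi\in C_c^\infty(B(0,1))$ such that the translates $\chi_z=\chi(\cdot-z)$, $z\in\Z^2$, satisfy $\sum_z\chi_z^2=1$. Let $B_z:=B(z,2)$ and
$$
M_z(t):=\int_{\R^2}\chi_z^2\rho\,\dd x,\qquad
\kappa_z(t)^2:=\int_{B_z}\big(|D\vp|^2+|\na F|^2+|\na^2u|^4+|\vp|^2\big)\,\dd x .
$$
According to \eqref{eq:sizes}, for all $t\in I$,
\begin{equation}\label{eq:sums}
\sum_zM_z(t)\lesssim N^2,\qquad\sum_z\kappa_z(t)^2\lesssim N^4 .
\end{equation}
We introduce a threshold for the local mass and a frequency,
\begin{equation}\label{eq:param}
\Lambda:=N^{1+2\delta},\qquad\lambda:=N^{1+6\delta}.
\end{equation}
Let $\vartheta:\R_+\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,+\infty)$, and set $\vartheta_z(t):=\vartheta(M_z(t)/\Lambda)$. The integral in \eqref{eq:key} is the sum of
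$$
\mathcal I_1:=\sum_z\int_I(1-\vartheta_z^2)\int_{\R^2}\chi_z^2F_kp_k\,\dd x\,\dd t
\quad\text{and}\quad
\mathcal I_2:=\sum_z\int_I\vartheta_z^2\int_{\R^2}\chi_z^2F_kp_k\,\dd x\,\dd t .
$$
They are estimated in Lemmas~\ref{lem:large} and~\ref{lem:small}, which together prove Proposition~\ref{propo:key}.

\subsection{Regions of large mass and the interaction Morawetz inequality}

When $M_z(t)>0$, we define the mean frequency $\xi^z\in\R^2$ of $\vp$ near $z$, and the deviation from it, by
$$
\xi^z_k:=\frac1{M_z}\int_{\R^2}\chi_z^2p_k\,\dd x,\qquad Z^z_k:=D_k\vp-\xi^z_kJ\vp,\qquad\sigma_z^2:=\int_{\R^2}\chi_z^2|Z^z|^2\,\dd x .
$$
We set $\sigma_z=0$ when $M_z=0$. Expanding the square gives
\begin{equation}\label{eq:variance}
\sigma_z^2=\int_{\R^2}\chi_z^2|D\vp|^2\,\dd x-M_z|\xi^z|^2 .
\end{equation}
The next lemma is a covariant version of the interaction Morawetz inequality of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} and of Planchon and Vega \cite{PV}. Inequalities of this type were applied to Schr\"odinger maps in \cite{Smi,TZ}. Here we only retain the kinetic term.

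\begin{lem}\label{lem:morawetz}
There holds
\begin{equation}
\sum_z\int_IM_z\,\sigma_z^2\,\dd t\lesssim N^5 .
\end{equation}
\end{lem}

\begin{proof}
Let $a(x)=(1+|x|^2)^{1/2}$ and
$$
\mathcal M(t):=\iint\pa_ja(x-y)\,p_j(t,x)\rho(t,y)\,\dd x\,\dd y .
$$
By \eqref{eq:sizes}, $\|\rho\|_1+\|\vp\cdot W\|_1\lesssim N^2$ and $\|p\|_1+\|R\|_1\lesssim N^3$. As $\na a$ and $\Delta^2a$ are bounded, we have $|\mathcal M|\lesssim N^5$, and Lemma~\ref{lem:laws} gives
$$
\frac{\dd\mathcal M}{\dd t}=2\iint\pa_{jk}a(x-y)\Big[(D_j\vp\cdot D_k\vp)(x)\rho(y)-p_j(x)p_k(y)\Big]\dd x\,\dd y+O(N^5).
$$
Since $\na^2a$ is even, the main term equals $\iint\pa_{jk}a(x-y)Q_{jk}(x,y)\,\dd x\,\dd y$, with
$$
Q_{jk}:=(D_j\vp\cdot D_k\vp)(x)\rho(y)+\rho(x)(D_j\vp\cdot D_k\vp)(y)-p_j(x)p_k(y)-p_k(x)p_j(y).
$$
For $h\in\R^2$ we have $|h_kp_k|\le|\vp|\,|h_kD_k\vp|$, so that the symmetric matrix $Q$ is nonnegative. Moreover $\na^2a\ge a^{-3}\,\mathrm{Id}$. Integrating in time, we obtain
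$$
\int_I\iint_{|x-y|\le2}Q_{kk}\,\dd x\,\dd y\,\dd t\lesssim N^5 .
$$
To conclude, observe that $\sum_z\chi_z^2(x)\chi_z^2(y)\le\mathbf 1_{|x-y|\le2}$, and that $\iint\chi_z^2(x)\chi_z^2(y)Q_{kk}\,\dd x\,\dd y=2M_z\sigma_z^2$ by \eqref{eq:variance}.
\end{proof}

\begin{lem}\label{lem:large}
We have $|\mathcal I_1|\lesssim N^{4-\delta}$.
\end{lem}

\begin{proof}
Only the pairs $(t,z)$ with $M_z(t)\ge\Lambda$ contribute. For such a pair,
$$
p_k=\xi^z_k\rho+J\vp\cdot Z^z_k,\qquad\pa_j\rho=2\vp\cdot Z^z_j .
$$
Using \eqref{eq:stress}, we integrate by parts in the term containing $\xi^z$:
$$
\int_{\R^2}\chi_z^2F_kp_k\,\dd x=\int_{\R^2}\chi_z^2F_k\,J\vp\cdot Z^z_k\,\dd x
+2\xi^z_k\int_{\R^2}S_{jk}\big(\chi_z^2\,\vp\cdot Z^z_j+\chi_z\pa_j\chi_z\,\rho\big)\,\dd x .
$$
The first integral is $O(\kappa_z\sigma_z)$. The second term is $O\big(|\xi^z|M_z^{1/2}(\sigma_z+\|\vp\|_{L^2(B_z)})\big)$, and $|\xi^z|M_z^{1/2}\le\kappa_z$ by \eqref{eq:variance}. Cauchy--Schwarz, \eqref{eq:sums} and Lemma~\ref{lem:morawetz} now give
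$$
|\mathcal I_1|\lesssim\sum_z\int_I\kappa_z\Big(\frac{M_z^{1/2}\sigma_z}{\Lambda^{1/2}}+\|\vp\|_{L^2(B_z)}\Big)\dd t
\lesssim N^2\Big(\frac{N^{5/2}}{\Lambda^{1/2}}+N\Big)\lesssim N^{4-\delta}.
$$
\end{proof}

\subsection{Bilinear estimates for the flat equation}

We shall use the following theorem of Tao \cite[Theorem 1.1]{Tao}, in dimension $2+1$.

\begin{thm}[\cite{Tao}]\label{thm:tao}
Let $K_1,K_2$ be disjoint closed squares in $\R^2$ and let $q>5/3$. If $\widehat{a_1}$ and $\widehat{a_2}$ are supported in $K_1$ and $K_2$, then
$$
\|e^{it\Delta}a_1\;e^{it\Delta}a_2\|_{L^q(\R\times\R^2)}\le C(q,K_1,K_2)\|a_1\|_2\|a_2\|_2 .
$$
\end{thm}

What matters is that $q$ can be taken smaller than $2$. We choose $q=7/4$. The separation assumption can be removed by putting a derivative on the product, through the usual decomposition into pairs of squares (see \cite{TVV}).

\begin{lem}\label{lem:null}
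For $j,k\in\{1,2\}$, set $\mathcal N_\lambda(v,w):=\pa_j\big(\overline{\eta_\lambda*v}\ \pa_k(\eta_\lambda*w)\big)$. Then
\begin{equation}
\|\mathcal N_\lambda(e^{it\Delta}a,e^{it\Delta}b)\|_{L^{7/4}(\R\times\R^2)}\lesssim\lambda^{12/7}\|a\|_2\|b\|_2 .
\end{equation}
\end{lem}

\begin{proof}
Let $a_1=\eta_\lambda*a$, $a_2=\pa_k\eta_\lambda*b$ and $v_m=e^{it\Delta}a_m$. Fix $\mu\in2^\Z$ and tile the frequency plane by squares of side $\mu/10$. A pair of squares $(K_1,K_2)$ contributes to $P_\mu(\overline{v_1}v_2)$ only if $K_2-K_1$ meets $\{\mu/2\le|\xi|\le2\mu\}$. In that case the distance between the squares lies in $[\mu/5,2\mu]$, and one of them is contained in $\{|\xi|\ge\mu/10\}$.

Each square belongs to a bounded number of such pairs. Up to dilations and translations, these pairs form finitely many configurations. By scaling and Galilean invariance, Theorem~\ref{thm:tao} therefore holds for them with a constant $C\mu^{2-4/q}=C\mu^{-2/7}$. Summing over the pairs with Cauchy--Schwarz, we get
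$$
\|P_\mu(\overline{v_1}v_2)\|_{L^{7/4}(\R\times\R^2)}\lesssim\mu^{-2/7}\Big(\|a_1\|_2\|\widehat{a_2}\|_{L^2(|\xi|\ge\mu/10)}+\|\widehat{a_1}\|_{L^2(|\xi|\ge\mu/10)}\|a_2\|_2\Big).
$$
As $|\widehat\eta(\xi)|\lesssim(1+|\xi|)^{-2}$, the parenthesis is at most $C\lambda\min(1,\lambda/\mu)\|a\|_2\|b\|_2$. The derivative $\pa_j$ costs a factor $\mu$, and $\sum_\mu\mu^{5/7}\lambda\min(1,\lambda/\mu)\lesssim\lambda^{12/7}$.
\end{proof}

We need to apply such estimates to functions which solve the Schr\"odinger equation only up to a large error. As in the works of Burq, G\'erard and Tzvetkov \cite{BGT} and of Koch and Tzvetkov \cite{KT}, this is done on short time intervals. Here their lengths are adapted to the function. Let
$$
L:=\pa_t-i\Delta .
$$

\begin{lem}\label{lem:short}
Let $q\in[1,2]$, and let $\mathcal B:H^2\times H^2\to L^q(\R^2)$ be a continuous sesquilinear map such that
$$
\|\mathcal B(e^{it\Delta}a,e^{it\Delta}b)\|_{L^q(\R\times\R^2)}\le\|a\|_2\|b\|_2\qquad\text{for all }a,b\in H^2 .
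$$
Then for all $v\in C^1(I;H^4)$,
\begin{equation}
\int_I\|\mathcal B(v,v)\|_q^q\,\dd t\lesssim\|v(t_0)\|_2^{2q}+\int_I\|v\|_2^{2q-1}\|Lv\|_2\,\dd t .
\end{equation}
\end{lem}

\begin{proof}
Let $\eps>0$ and $n(t):=\|v(t)\|_2+\eps$. Starting from $s_0=t_0$, cut $I$ into consecutive intervals $I_m=[s_m,s_{m+1}]$, $0\le m\le m_*$, such that
$$
\int_{I_m}\|Lv\|_2\,\dd t\le\frac{n(s_m)}2,
$$
with equality for $m<m_*$. There are finitely many of them, because $n\ge\eps$. On $I_m$, the Duhamel formula reads
$$
v(t)=e^{i(t-s_m)\Delta}v(s_m)+\int_{I_m}\mathbf 1_{s<t}\,e^{i(t-s)\Delta}Lv(s)\,\dd s .
$$
It shows that $\frac12n(s_m)\le n(t)\le\frac32n(s_m)$ on $I_m$. By the Minkowski inequality, it also gives
$$
\|\mathcal B(v,v)\|_{L^q(I_m\times\R^2)}\le\big(\tfrac32n(s_m)\big)^2 .
$$
For $m<m_*$, we have $n(s_m)^{2q}\lesssim\int_{I_m}n^{2q-1}\|Lv\|_2\,\dd t$. For the last interval, either $m_*=0$, or $n(s_{m_*})\le\frac32n(s_{m_*-1})$. We sum over $m$ and let $\eps\to0$.
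\end{proof}

Up to a constant factor, the lemma applies to $\mathcal B(v,w)=\overline vw$ with $q=2$, by the Strichartz inequality $\|e^{it\Delta}a\|_{L^4(\R\times\R^2)}\lesssim\|a\|_2$. By Lemma~\ref{lem:null}, it also applies to $\mathcal B=\lambda^{-12/7}\mathcal N_\lambda$ with $q=7/4$.

\subsection{Regions of small mass}

We first reduce \eqref{eq:phi} to a flat equation near each point $z$. No global gauge is needed.

\begin{lem}\label{lem:frame}
If $\eps_0$ is small enough, there are smooth functions $g_z:I\times\R^2\to\mathbb C$, supported in $I\times B(z,1)$, such that $|g_z|=\vartheta_z\chi_z|\vp|$ and
\begin{gather}
\big|\vartheta_z^2\chi_z^2p_k-\Im(\overline{g_z}\,\pa_kg_z)\big|\lesssim\chi_z^2|\vp|^2,\label{eq:gp}\\
\|g_z\|_2^2\le\min(2\Lambda,M_z),\qquad\|g_z\|_4^2+\|\na g_z\|_2+\|Lg_z\|_2\lesssim\kappa_z .\label{eq:gz}
\end{gather}
\end{lem}

\begin{proof}
We have $|u-\eta*u|\le\eps_0$ and $|\pa_t(\eta*u)|=|\pa_k\eta*(u\times\pa_ku)|\le C\eps_0$. Hence $|u(t,x)-u(t_0,z)|\le C_0\eps_0$ on $I\times B(z,1)$, for an absolute constant $C_0\ge1$. We take $\eps_0=1/C_0$, so that $u$ maps this cylinder into the cap $\{y\in\Sp:\ y\cdot u(t_0,z)\ge1/2\}$.

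Fix once and for all a smooth unit tangent vector field on a closed hemisphere. Rotating it and composing with $u$, we get a unit field $e$ on $I\times B(z,1)$ such that $e\cdot u=0$ and
$$
D_ae=\mathcal A_aJe,\qquad|\mathcal A_a|\lesssim|\pa_au|,\qquad|\na\mathcal A_k|\lesssim|\na^2u| .
$$
Represent a tangent field $V$ by $\widetilde V=V\cdot e+i\,V\cdot Je$. Then $J$ becomes the multiplication by $i$, and $D_a$ becomes $\pa_a+i\mathcal A_a$. Thus $p_k=\Im(\overline{\widetilde\vp}\,\pa_k\widetilde\vp)+\mathcal A_k\rho$, and \eqref{eq:phi} becomes
$$
L\widetilde\vp=-2\mathcal A_k\pa_k\widetilde\vp-\big(i\mathcal A_t+\pa_k\mathcal A_k+i\mathcal A_k\mathcal A_k\big)\widetilde\vp+\widetilde W .
$$
In particular, $|\na\widetilde\vp|+|L\widetilde\vp|\lesssim|D\vp|+|\na^2u|^2+|\vp|$. The function $f_z:=\chi_z\widetilde\vp$ therefore satisfies
$$
\|f_z\|_2^2=M_z,\qquad\|f_z\|_4^2+\|\na f_z\|_2+\|Lf_z\|_2\lesssim\kappa_z .
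$$
Set $g_z:=\vartheta_zf_z$. Only the bound on $Lg_z=\vartheta_zLf_z+\vartheta_z'f_z$ remains to be checked. Since $|M_z'|\le2\|f_z\|_2\|Lf_z\|_2$,
\[
|\vartheta_z'|\,\|f_z\|_2\lesssim\mathbf 1_{M_z\le2\Lambda}\,\frac{M_z}{\Lambda}\,\|Lf_z\|_2\lesssim\kappa_z .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:small}
We have $|\mathcal I_2|\lesssim N^{4-\delta}$.
\end{lem}

\begin{proof}
Split $g_z=g_z^\flat+g_z^\sharp$, with $g_z^\flat:=\eta_\lambda*g_z$. Both pieces are supported in $I\times B_z$ and satisfy \eqref{eq:gz} up to constants. In addition, $\|g_z^\sharp\|_2\lesssim\kappa_z/\lambda$. By \eqref{eq:gp} and $\|\vp\|_3^3\lesssim N^3$, we have $\mathcal I_2=\mathcal I^\sharp+\mathcal I^\flat+O(N^3)$, where
\begin{align*}
\mathcal I^\sharp&:=\sum_z\int_I\int_{\R^2}F_k\Im\big(\overline{g_z^\sharp}\,\pa_kg_z+\overline{g_z^\flat}\,\pa_kg_z^\sharp\big)\,\dd x\,\dd t,\\
\mathcal I^\flat&:=\sum_z\int_I\int_{\R^2}F_k\Im\big(\overline{g_z^\flat}\,\pa_kg_z^\flat\big)\,\dd x\,\dd t .
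\end{align*}

We begin with $\mathcal I^\sharp$. After integrating by parts to remove the derivative from $g_z^\sharp$, the integral in $x$ is bounded by
$$
C\|g_z^\sharp\|_4\Big(\|F\|_{L^4(B_z)}\|\na g_z\|_2+\|\na F\|_{L^2(B_z)}\|g_z\|_4\Big)\lesssim\|g_z^\sharp\|_4\,\kappa_z^{3/2}.
$$
Lemma~\ref{lem:short} with $q=2$ and \eqref{eq:sums} give
$$
\sum_z\int_I\|g_z^\sharp\|_4^4\,\dd t\lesssim\sum_z\Big(\frac{\Lambda}{\lambda^2}\,\kappa_z(t_0)^2+\frac\Lambda\lambda\int_I\kappa_z^2\,\dd t\Big)\lesssim\frac\Lambda\lambda\,N^4=N^{4-4\delta}.
$$
By the H\"older inequality in $(t,z)$, we conclude that $|\mathcal I^\sharp|\lesssim N^{1-\delta}(N^4)^{3/4}=N^{4-\delta}$.

In $\mathcal I^\flat$, we use \eqref{eq:stress} once more. Since $\|S\|_{7/3}\lesssim1$ and the balls $B_z$ have bounded overlap,
$$
|\mathcal I^\flat|=\Big|\sum_z\int_I\int_{B_z}S_{jk}\,\pa_j\Im\big(\overline{g_z^\flat}\,\pa_kg_z^\flat\big)\,\dd x\,\dd t\Big|
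\lesssim\Big(\sum_z\int_I\big\|\na\big(\overline{g_z^\flat}\,\na g_z^\flat\big)\big\|_{7/4}^{7/4}\,\dd t\Big)^{4/7}.
$$
By Lemmas~\ref{lem:null} and~\ref{lem:short}, followed by \eqref{eq:gz} and \eqref{eq:sums}, the last sum is at most
\begin{align*}
C\lambda^3\sum_z\Big(\|g_z(t_0)\|_2^{7/2}+\int_I\|g_z\|_2^{5/2}\|Lg_z\|_2\,\dd t\Big)
&\lesssim\lambda^3\Lambda^{3/4}\sum_z\Big(M_z(t_0)+\int_IM_z^{1/2}\kappa_z\,\dd t\Big)\\
&\lesssim\lambda^3\Lambda^{3/4}N^3 .
\end{align*}
In view of \eqref{eq:param}, this gives $|\mathcal I^\flat|\lesssim N^{(27+78\delta)/7}$. The exponent is at most $4-\delta$ because $\delta\le1/85$.
\end{proof}

\section{Lower bounds on the blow-up rate}\label{sec5}

\subsection{Growth of the $\dot H^3$ norm under a Lipschitz bound}

We first iterate Proposition~\ref{propo:key}.

\begin{lem}\label{lem:iterate}
Let $u$ be a smooth solution on $[t_0,t_1]$, and let $\ell>0$ be a constant such that $|\na u|\le\eps_0\ell$ on $[t_0,t_1]\times\R^2$. Then
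\begin{equation}
\big|H_\ell(t_1)^{\delta/4}-H_\ell(t_0)^{\delta/4}\big|\lesssim\ell^\delta+\ell^{2+\delta}(t_1-t_0).
\end{equation}
\end{lem}

\begin{proof}
The map $u(\ell^{-2}t,\ell^{-1}x)$ is a solution with the same energy, and its functional $H_1$ equals $\ell^{-4}H_\ell(\ell^{-2}t)$. We may thus assume that $\ell=1$. By subdivision, it is enough to consider $I=[t_0,t_1]$ of length at most $1$. Then \eqref{eq:G} and \eqref{eq:coercive} show that $H_1\approx N^4$ on $I$, with $N$ as in Proposition~\ref{propo:key}. By \eqref{eq:H} and \eqref{eq:key},
\[
\big|H_1(t_1)^{\delta/4}-H_1(t_0)^{\delta/4}\big|\lesssim N^{\delta-4}\,|H_1(t_1)-H_1(t_0)|\lesssim1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Assume first that $u$ is smooth. The sets $I_m:=\{s\in[0,t]:\ 2^{m-1}<\ell(s)\le2^m\}$ which are not empty form a partition of $[0,t]$ into consecutive intervals, indexed by $m_0\le m\le m_1$. Let $\ell_m:=2^m/\eps_0$. By Lemma~\ref{lem:iterate}, the increment of $H_{\ell_m}^{\delta/4}$ across $I_m$ is at most
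$$
C2^{m\delta}+C\int_{I_m}\ell(s)^{2+\delta}\,\dd s .
$$
At the common endpoint of $I_m$ and $I_{m+1}$, we have $H_{\ell_{m+1}}^{\delta/4}\le H_{\ell_m}^{\delta/4}+C2^{m\delta}$, by subadditivity of $r\mapsto r^{\delta/4}$. Summing over $m$, we get
$$
H_{\ell_{m_1}}(t)^{\delta/4}\le H_{\ell_{m_0}}(0)^{\delta/4}+C\ell(t)^\delta+C\int_0^t\ell(s)^{2+\delta}\,\dd s ,
$$
and \eqref{eq:growth} follows from \eqref{eq:coercive}.

For a general solution, we apply \eqref{eq:growth} to the solutions $u^n$ of Lemma~\ref{lem:approx}, with $\ell+\eps$ in place of $\ell$. We then let $n\to+\infty$ and $\eps\to0$.
\end{proof}

\subsection{Blow-up rate of the $\dot H^3$ norm}

\begin{proof}[Proof of Theorem~\ref{thm:H3}]
By Lemma~\ref{lem:approx}, we may use \eqref{eq:G}. As $\|\na u\|_\infty^2\lesssim G^{1/2}$, the criterion \eqref{eq:crit} shows that $G$ is unbounded near $T$, and \eqref{eq:G} shows that $|\frac{\dd}{\dd t}G^{-1/2}|\lesssim1$. Hence $G^{-1/2}\lesssim T-t$, which means that
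$$
Y(t):=(T-t)\,G(t)^{1/2}\gtrsim1 .
$$
Let $s=T-t$. We apply the inequality $\|\na w\|_\infty\lesssim\|w\|_2^{1/3}\|\na^3w\|_2^{2/3}$ to $w=u(t)-U_s$. By Proposition~\ref{propo:trace},
$$
\sqrt s\,\|\na u(t)\|_\infty\lesssim\omega(s)+\omega(s)^{1/3}\big(Y+\omega(s)\big)^{2/3}\lesssim\omega(s)^{1/3}Y^{2/3}.
$$
In the variable $\tau=-\log(T-t)$, the estimate \eqref{eq:G} now gives
$$
\frac{\dd}{\dd\tau}\log Y\le-1+C\,\omega(e^{-\tau})^{2/3}\,Y^{4/3}.
$$
The bounded function $\zeta:=Y^{-4/3}$ thus satisfies $\frac{\dd\zeta}{\dd\tau}\ge\frac43\zeta-C\omega(e^{-\tau})^{2/3}$. Integrating from $\tau$ to $+\infty$, we find
$$
\zeta(\tau)\lesssim\int_\tau^{+\infty}e^{-\frac43(\tau'-\tau)}\,\omega(e^{-\tau'})^{2/3}\,\dd\tau' .
$$
By \eqref{eq:omega}, the function $\tau\mapsto\omega(e^{-\tau})^{2/3}$ tends to $0$ as $\tau\to+\infty$, and its norm in $L^3(\R)$ is $O(1)$. Therefore $\zeta(\tau)\to0$, and Young's inequality gives $\int Y^{-4}\,\dd\tau=\int\zeta^3\,\dd\tau\lesssim1$. Since $Y\approx(T-t)X$, this is \eqref{eq:H3}.
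\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In this proof, constants may depend on the solution. By scaling, we can take $T=1$. Let $\Theta(t):=1+|\log(1-t)|$, and assume by contradiction that
\begin{equation}\label{eq:contra}
(1-t)^{\alpha/2}[u(t)]_\alpha\lesssim\Theta(t)^\theta\qquad\text{on }[0,1).
\end{equation}
Introduce the nondecreasing function
$$
A(t):=1+\sup_{s\le t}\sqrt{1-s}\,\|\na u(s)\|_\infty ,
$$
which is finite for $t<1$. We apply Theorem~\ref{thm:growth} on $[0,t]$ with $\ell(s)=A(t)/\sqrt{1-s}$. Since $\int_0^t\ell^{2+\delta}\,\dd s\lesssim A(t)^{2+\delta}(1-t)^{-\delta/2}$ and $2(2+\delta)/\delta=402$, we obtain
\begin{equation}\label{eq:XA}
(1-t)X(t)\lesssim A(t)^{402}.
\end{equation}
Next, $\|P_\mu\na u\|_\infty\lesssim\min(\mu^{1-\alpha}[u]_\alpha,\mu^{-1}X)$. Summing over $\mu$ yields $\|\na u\|_\infty^{2-\alpha}\lesssim[u]_\alpha X^{1-\alpha}$, that is
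$$
\big(\sqrt{1-s}\,\|\na u(s)\|_\infty\big)^{2-\alpha}\lesssim(1-s)^{\alpha/2}[u(s)]_\alpha\,\big((1-s)X(s)\big)^{1-\alpha}.
$$
Taking the supremum over $s\le t$ and using \eqref{eq:contra} and \eqref{eq:XA}, we get
$$
A(t)^{2-\alpha}\lesssim\Theta(t)^\theta A(t)^{402(1-\alpha)} .
$$
For $\alpha=999/1000$, we have $2-\alpha-402(1-\alpha)>1/2$, and so $A\lesssim\Theta^{2\theta}$. Going back to \eqref{eq:XA}, we deduce that
$$
(1-t)X(t)\lesssim\Theta(t)^{804\theta}\le\Theta(t)^{1/4}.
$$
Consequently,
$$
\int_0^1\big((1-t)X(t)\big)^{-4}\frac{\dd t}{1-t}\gtrsim\int_0^1\frac{\dd t}{(1-t)\Theta(t)}=+\infty .
$$
This contradicts Theorem~\ref{thm:H3}, and Theorem~\ref{thm:main} is proved.
\end{proof}

\end{document}
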